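\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb}

\def\C{{\mathbb C}}
\def\cO{{\mathcal{O}}}
\def\cL{{\mathcal{L}}}
\def\cN{{\mathcal{N}}}
\def\cM{{\mathcal{M}}}
\def\oM{{\overline{\mathcal{M}}}}
\def\d{{\partial}}
\def\eps{{\varepsilon}}
\def\bp{{\mathbf p}}
\def\bq{{\mathbf q}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}

\title[Higher genus without semisimplicity]
{Frobenius manifolds in higher genus without semisimplicity}
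\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Getzler's genus~$1$ equation has a holomorphic solution
near a generic point of every Frobenius manifold, and we give a formula
for it. In the semisimple case the formula becomes the $G$-function of
Dubrovin-Zhang and Givental. If the Frobenius manifold is of exponential
type, we show that its germ at a generic point extends to a cohomological
field theory in all genera. These extensions lie in one orbit of the
Givental group if and only if the germ is semisimple. The proofs use
triangular normal forms for solutions of the commutativity equation.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The genus~$0$ part of a cohomological field theory (CohFT) is a formal
Frobenius manifold~\cite{KonMan}. Manin raised the converse question in
1998: which abstract Frobenius manifolds can be extended to higher
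genus, and how~\cite{Man}?

At a semisimple point the answer is complete. Dubrovin and Zhang solved
Getzler's genus~$1$ equation~\cite{DubZha,Get}, confirming a formula
proposed by Givental~\cite{Giv1}. Givental then constructed the
potentials of all genera by means of a group action~\cite{Giv2,Giv3},
and Teleman proved that this action produces every semisimple
CohFT~\cite{Tel}. All these constructions begin by diagonalizing the
multiplication. So does the theorem of Shadrin and
Zvonkine~\cite[Theorem~4.1]{ShaZvo}, which isolates the genus~$0$
mechanism: the Givental group takes a solution of the commutativity
equation with distinct eigenvalues to a diagonal one. None of this
applies to a Frobenius manifold that is nowhere semisimple.

In this paper we work with triangular matrices instead. Near a generic
point every solution of the commutativity equation can be
triangularized, once a root of the spectral parameter $z$ is adjoined.
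This lets us answer Manin's question at generic points, in genus~$1$ for
all Frobenius manifolds (Theorem~\ref{Thm:genus1}), and in all genera for
those that need no root of $z$ (Theorem~\ref{Thm:all}).

\subsection{Frobenius manifolds and pencils}

Our statements are local. A \emph{Frobenius manifold} is a connected
open subset $U$ of a vector space $V\simeq\C^N$, with a nondegenerate
symmetric form $\eta$ on $V$, a vector $e\in V$, and a holomorphic
function $F$ on $U$. The product defined by
$\eta(p\circ q,n)=\d_p\d_q\d_nF$ must be associative, with unit $e$. We
do not require an Euler field, and there are no odd variables.

For a function $f$ we write $f_p$ and $f_{p,q}$ for the values of its
differential and of its Hessian in the linear coordinates of~$V$. These
expressions are tensorial: if $p$ and $q$ are vector fields, they are not
differentiated.

There is a map $M:U\to\End V$ with $M_p\,q=p\circ q$, and the vector
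$M_{p,q}\,n$ is symmetric in $p,q,n$. The map $M$ solves the
\emph{commutativity equation} $dM\wedge dM=0$. Any solution of this
equation, on an open subset of any vector space, gives a
\emph{pencil of flat connections}
$$
\nabla=d-\frac1z\,dM .
$$

We say that a property holds at a \emph{generic point} if it holds at
every point of a dense open subset of $U$.

\subsection{Cohomological field theories}

A \emph{CohFT} on $(V,\eta,e)$ is a collection of $S_n$-equivariant maps
$\Omega_{g,n}:V^{\otimes n}\to H^{\rm even}(\oM_{g,n},\C)$,
$2g-2+n>0$, with two properties. First, the pull-back of $\Omega_{g,n}$
under a gluing map, separating or not, is obtained by inserting
$\eta^{-1}$ at the two branches of the node. Second,
$\Omega_{0,3}(p,q,e)=\eta(p,q)$, and inserting $e$ at an extra point is
the pull-back under the forgetful map. A \emph{CohFT in genus $\le1$} is
the same structure for $g\le1$ only. We say that $\Omega$ \emph{extends}
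the Frobenius manifold at $t_0$ if the integrals of $\Omega_{0,n}$ are
the $n$th derivatives of $F$ at $t_0$.

\subsection{Getzler's equation}\label{Ssec:Getzler}

Fix a constant vector $a\in V$ and denote the derivative along $a$ by a
prime. The powers $a^2=a\circ a$, $a^3$, $a^4$ are vector fields. Put
$$
b=M''a,\qquad c=M''a^2,\qquad\text{so that}\qquad
(a^2)'=b,\qquad (a^3)'=c+a\circ b .
$$
Introduce two differential operators, both quartic in $a$:
$$
\cL f=3f_{a^2,a^2}-4f_{a,a^3}-f_c+2f_{a\circ b},
\qquad
\cN f=4f_{a,b}+f_{b'} .
$$
Getzler's relation on $\oM_{1,4}$ requires the genus~$1$ potential $G$ to
satisfy
\begin{equation}\label{Eq:Getzler}
\cL G+\frac1{24}\,\cN(\tr M)=\frac14\tr\bigl((M'')^2\bigr)
\qquad\text{for all } a\in V .
\end{equation}
This is Equation~(6.1) of~\cite{DubZha}, written without indices.

\begin{theorem}\label{Thm:genus1}
Near a generic point of any Frobenius manifold,
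Equation~\eqref{Eq:Getzler} has a holomorphic solution, given by
Formula~\eqref{Eq:G} below. At such a point the Frobenius manifold
extends to a CohFT in genus $\le1$.
\end{theorem}

The word ``generic'' cannot be removed. For generically semisimple
manifolds it is known that $G$ may be singular along the
caustic~\cite{Her,Str}. Example~\ref{Ex:dim8} shows the same for a
nowhere semisimple manifold.

\subsection{Exponential type}

\begin{definition}\label{Def:exp}
A solution of the commutativity equation, or a Frobenius manifold, is of
\emph{exponential type} if near a generic point its pencil has a basis of
formal flat sections $e^{u_i/z}v_i$. Here the $u_i$ are holomorphic
functions, not necessarily distinct, and the $v_i$ are formal Laurent
series in $z$ with holomorphic coefficients.
\end{definition}

The name comes from Katzarkov, Kontsevich, and Pantev~\cite{KKP}. Their
condition concerns the connection in the $z$-direction, and it implies
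ours (Remark~\ref{Rem:KKP}). They conjectured it for quantum cohomology;
see~\cite{Che,PomSei} for the small quantum connection of monotone
manifolds.

\begin{theorem}\label{Thm:all}
At a generic point, a Frobenius manifold of exponential type extends to a
CohFT in all genera. If the manifold is nowhere semisimple, the
extensions at this point meet uncountably many orbits of the Givental
group.
\end{theorem}

At a semisimple point all extensions lie in one orbit~\cite{Tel}. Thus
the second assertion is a converse to Teleman's theorem in this class of
manifolds.

We do not know whether the first assertion holds for all Frobenius
manifolds. Corollary~\ref{Cor:tangent} shows that it becomes true after
tensoring with the dual numbers. When there is an Euler field, we do not
claim that our extensions are homogeneous.

\section{Formal solutions of a pencil}\label{Sec:formal}

In this section $U$ is a polydisc and $\cO$ is its ring of holomorphic
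functions. To \emph{shrink} $U$ is to replace it by a nonempty open
polydisc inside it, possibly with a different center. If a statement
becomes true after finitely many shrinkings of an arbitrary polydisc,
then it holds near a generic point.

A nonzero element of $\cO((y))$ becomes invertible after one shrinking.
We can therefore do any finite amount of linear algebra over $\cO((y))$
as over a field.

A \emph{formal solution} of a connection $d-A$ on $\cO((y))^N$ is an
expression $e^\varphi v$, where $\varphi\in y^{-1}\cO[y^{-1}]$,
$v\in\cO((y))^N$, and $dv+v\,d\varphi=Av$. The \emph{exponent} $\varphi$
matters only through $d\varphi$, so we may discard its constant
coefficients.

The next proposition is the Hukuhara-Turrittin reduction of a system
with a small parameter~\cite{Tur,Was}. We include a proof, since we need
several variables and a common domain for all coefficients.

\begin{proposition}\label{Prop:HT}
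Let $d-A$ be a flat connection on $\cO((y))^N$. After shrinking $U$ and
replacing $y$ by a root of it, there are formal solutions
$e^{\varphi_i}v_i$ such that $v_1,\dots,v_N$ is a basis.
\end{proposition}

\begin{proof}
Write $\d=\d/\d t^1$.

\emph{Step 1: a monic operator $P=\sum_{j\le n} p_j\d^j$, $n\ge1$, has a
nonzero solution $e^\varphi f$.} For rational $\sigma>0$, substitute
$Xy^{-\sigma}$ for $\d$, and let $P_\sigma\in\cO[X]$ be the coefficient
of the lowest power of $y$. If $\d\varphi=\omega y^{-\sigma}$, then
replacing $P$ by $e^{-\varphi}Pe^\varphi$ replaces $P_\sigma(X)$ by
$P_\sigma(X+\omega)$.

Suppose that $P_\sigma$ vanishes at $X=0$ to order $m\ge1$, as it does
for large $\sigma$. Then $\ord p_j>\ord p_m$ for $j>m$, where $\ord$ is
the order in $y$. If $\ord p_j<\ord p_m$ for some $j<m$, put
$$
\sigma_1=\max_{j<m}\frac{\ord p_m-\ord p_j}{m-j}\in(0,\sigma).
$$
The polynomial $P_{\sigma_1}$ has degree $m$ and is not a monomial. After
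shrinking, it has a nonzero root $\omega\in\cO$, of multiplicity
$m_1\le m$. Conjugate $P$ to move this root to~$0$, and repeat with
$(\sigma_1,m_1)$.

If $m_1=m$, the coefficient of $X^{m-1}$ in $P_{\sigma_1}$ is nonzero, so
$\sigma_1=\ord p_m-\ord p_{m-1}$ and no new root of $y$ is needed. Hence
the numbers $\sigma$ decrease in a discrete set, and the process stops.
At that moment $\ord p_j\ge\ord p_m$ for all $j<m$. The lowest term of
$P$ in $y$ is then a differential operator of order $m\ge1$, whose
leading coefficient is invertible after shrinking. It has a nonzero
kernel and is surjective on $\cO$, so we can solve $Pf=0$ order by order.

\emph{Step 2: the equation along $\d$ has a basis of formal solutions.}
Take a nonzero vector $w$. If its covariant derivatives along $\d$ do not
span the module, they span a proper invariant submodule. If they do, let
$P$ be the monic operator of order $N$ that kills $w$. Sending $w$ to the
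solution of Step~1 defines a horizontal surjection onto
$\cO((y))e^\varphi$. By induction on the rank, the system can be made
triangular, with diagonal entries of the form $\d\varphi_i$.

It remains to solve equations $\d f+\omega f=g$ with
$\omega\in y^{-1}\cO[y^{-1}]$. If $\omega=0$ we integrate. Otherwise we
shrink and take $f=\sum_{k\ge0}(-\omega^{-1}\d)^k(\omega^{-1}g)$.

\emph{Step 3: the other variables.} Normalize the exponents of Step~2 to
vanish on a slice $t^1={\rm const}$, and let $\Phi=\diag(\varphi_i)$. In
the basis of Step~2 the connection is $d-d\Phi-X$, where $X$ has no
$dt^1$-component. Flatness gives $\d X=[\d\Phi,X]$. Comparing orders in
$y$, we see that $X_{ij}=0$ if $\varphi_i\ne\varphi_j$. The other entries
do not depend on $t^1$. Thus, on each block with a common exponent, $d-X$
is a flat connection in fewer variables, and we conclude by induction.
\end{proof}

Apply this to a pencil $d-dM/z$. We obtain an integer $r\ge1$ and a basis
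of formal solutions $e^{\varphi_i}v_i$, where $z=y^r$.

\begin{lemma}\label{Lem:frame}
After shrinking, there is a basis $P$ of $V\otimes\cO[[y]]$ whose first
$j$ vectors have the same span over $\cO((y))$ as $v_1,\dots,v_j$, for
every $j$, and in which the connection matrix
\begin{equation}\label{Eq:A}
A=z^{-1}P^{-1}\,dM\,P-P^{-1}dP
\end{equation}
is upper triangular with diagonal entries $d\varphi_i$. Consequently,
\begin{equation}\label{Eq:exponent}
z\varphi_i=u_i+\sum_{k=1}^{r-1}u_{i,k}\,y^k,
\end{equation}
where $du_1,\dots,du_N$ are the eigenvalues of $dM$.
\end{lemma}

\begin{proof}
Multiply $v_1$ by a power of $y$ so that it has order~$0$. Shrink $U$ and
complete it to a basis of $V\otimes\cO[[y]]$. Then pass to the quotient
and repeat with $v_2$, and so on. This writes the matrix
$(v_1,\dots,v_N)$ as $P$ times an upper triangular matrix with powers of
$y$ on the diagonal, which proves the first claim. By~\eqref{Eq:A}, the
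matrix $zA$ has no pole and is conjugate to $dM$ modulo $y$. This
gives~\eqref{Eq:exponent}.
\end{proof}

If all the functions $u_{i,k}$ are constant, we can take $r=1$. Indeed,
write $v_i=\sum_{k<r}y^kv_{i,k}(z)$. Every $e^{u_i/z}v_{i,k}$ is a
solution, and we can choose a basis among them. So exponential type means
precisely that the $u_{i,k}$ are constant.

\begin{remark}\label{Rem:KKP}
An Euler field extends $\nabla$ to a flat connection in $t$ and~$z$. The
condition of~\cite{KKP} is that, for fixed $t$, the exponents of the
connection in the $z$-direction lie in $\C z^{-1}$. Assume this for
generic~$t$, and let $\varphi$ be one of the $\varphi_i$. The
$\C((y))$-span of the $v_j$ with exponent $\varphi$ is preserved by
$\nabla_{\d/\d z}+\d\varphi/\d z$. So the connection in the $z$-direction
at $t$ contains a fixed connection twisted by $e^{\varphi(t)}$. It follows
that $\varphi(t_1)-\varphi(t_2)\in\C z^{-1}$, which is our condition.
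\end{remark}

\section{Getzler's operator}\label{Sec:operator}

We return to a Frobenius manifold and to the notation of
Section~\ref{Ssec:Getzler}. The solution of Getzler's equation will be a
sum of three terms, and here we compute the action of $\cL$ on each kind
of term.

\subsection{Multiplicative maps}

\begin{definition}
A holomorphic map $X$ from $U$ to a finite-dimensional associative
algebra is \emph{multiplicative} if $X_{p\circ q}=X_pX_q$ for all $p,q$.
\end{definition}

For instance, $M$ is multiplicative.

\begin{lemma}\label{Lem:mult}
If $X$ is multiplicative, then $\cL X=-[X',[X',X'']]$. In particular,
$\cL X=0$ if the algebra is commutative.
\end{lemma}

\begin{proof}
Differentiating the definition along $n$ gives the tensorial identity
$$
X_{n,\,p\circ q}=X_{n,p}X_q+X_pX_{n,q}-X_{M_{n,p}\,q}.
$$
Put $C=X'$ and take $(n,p,q)=(a,a,a)$, $(a,a,a^2)$, and $(a^2,a,a)$:
\begin{align*}
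X_{a,a^2}&=C'C+CC'-X_b,\\
X_{a,a^3}&=C'C^2+CC'C+C^2C'-X_{a\circ b}-X_c,\\
X_{a^2,a^2}&=C'C^2+2CC'C+C^2C'-2X_{a\circ b}-X_c.
\end{align*}
Hence $\cL X=-C'C^2+2CC'C-C^2C'$.
\end{proof}

\subsection{Logarithms of flat coordinates}

If $\psi$ is a flat section of the pencil, then the function
$I=\eta(\psi,e)$ satisfies
\begin{equation}\label{Eq:I}
zI_p=\eta(\psi,p),\qquad zI_{p,q}=I_{p\circ q}.
\end{equation}
In particular, $I\ne0$ if $\psi\ne0$. The logarithm of $I$ satisfies an
identity similar to the KP equation, with $a,a^2,a^3$ in the role of the
first three flows.

\begin{lemma}\label{Lem:log}
The function $\ell=\log I$ satisfies
$$
\cL\ell=z\,\cN\ell-z^2\bigl(\ell''''+6(\ell'')^2\bigr).
$$
\end{lemma}

\begin{proof}
Differentiating along $a$ and using~\eqref{Eq:I}, we get
$$
zI''=I_{a^2},\qquad z^2I'''=I_{a^3}+zI_b,\qquad
z^2I''''=z^{-1}I_{a^4}+I_c+2I_{a\circ b}+zI_{b'}.
$$
Therefore
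$\cL I=-z^{-1}I_{a^4}-I_c+2I_{a\circ b}=z\,\cN I-z^2I''''$. By the chain
rule,
\begin{align*}
\cL\ell-z\,\cN\ell
&=\frac{\cL I-z\,\cN I}{I}
-\frac{3(I_{a^2})^2-4I'(I_{a^3}+zI_b)}{I^2}\\
&=-z^2\,\frac{II''''-4I'I'''+3(I'')^2}{I^2}.
\end{align*}
The last fraction equals $\ell''''+6(\ell'')^2$.
\end{proof}

\subsection{Gauge transformations}

The $1$-form in the next lemma is modeled on the Jimbo-Miwa-Ueno
form~\cite{JMU}.

\begin{lemma}\label{Lem:tau}
Let $X:U\to\End W$ be multiplicative. Suppose that a gauge transformation
$R=R_0(1+z\rho+z^2\rho_2+\cdots)$, with $R_0$ invertible, takes $d-dX/z$
to $d-A$, that is,
$$
dR=AR-z^{-1}R\,dX,\qquad A=z^{-1}A_{-1}+A_0+zA_1+\cdots .
$$
Suppose also that $\tr\bigl(A_1(p)A_{-1}(q)\bigr)=0$ for all $p,q$. Then
$\tr(\rho\,dX)$ is closed, and its primitive $\tau$ satisfies
$$
2\cL\tau=\tr(D^2)-\tr\bigl((X'')^2\bigr),\qquad
D=A_{-1}(a)'-[A_0(a),A_{-1}(a)].
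$$
\end{lemma}

\begin{proof}
A gauge transformation independent of $z$ conjugates $A_{-1}$, $A_1$,
and~$D$. So we may assume that $R_0=1$. Expanding in $z$ gives
$$
A_{-1}=dX,\qquad A_0=[\rho,dX],\qquad
d\rho=[dX,\rho_2]+[\rho,dX]\rho+A_1 .
$$
The matrices $X_p$ commute. Hence, for constant $p$ and $q$,
\begin{equation}\label{Eq:hess}
\d_p\tr(\rho X_q)=\tr(\rho X_{p,q})+\tr(\rho X_p\rho X_q)
-\tr(\rho^2X_pX_q).
\end{equation}
This is symmetric in $p$ and $q$, so $\tau$ exists. Put $C=X'$ and
$K=[C,[C,\rho]]$. Then $D=C'-K$, and~\eqref{Eq:hess} yields
$$
\cL\tau=\tr(\rho\,\cL X)+3\tr(\rho C^2\rho C^2)-4\tr(\rho C\rho C^3)
+\tr(\rho^2C^4).
$$
By Lemma~\ref{Lem:mult} the first term is $-\tr(KC')$. The other three add
up to $\frac12\tr(K^2)$.
\end{proof}

\subsection{A quadratic form}

Regard $\C[[y]]$ as a free module over $\C[[z]]$, $z=y^r$, with basis
$1,y,\dots,y^{r-1}$. Let $S$ be the nilpotent $r\times r$ matrix that
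takes $y^j$ to $y^{j+1}$ for $j<r-1$, and let $T$ be its transpose. For
$0\le k<r$, multiplication by $y^k$ has the matrix $S^k+zT^{r-k}$.

For a series $w=\sum_{k\ge0}w_ky^k$ put
$$
w_+=\sum_{k=1}^{r-1}w_kS^k,\qquad w_-=\sum_{k=1}^{r-1}w_kT^{r-k},\qquad
Q(w)=\tr\bigl([w_-,w_+]^2\bigr).
$$
The quartic form $Q$ will be the error caused by the root of $z$. We
cancel it with the symmetric bilinear form
$$
\beta(f,g)=\sum_{m=1}^{2r-1}\min(m,2r-m)\,f_m\,g_{2r-m}
$$
on $\C[y]/(y^{2r})$.

\begin{lemma}\label{Lem:beta}
We have $3\beta(w^2,w^2)-4\beta(w,w^3)=Q(w)$. Consequently, every
multiplicative map $s:U\to\C[y]/(y^{2r})$ satisfies
$\cL\,\beta(s,s)=2Q(s')$.
\end{lemma}

\begin{proof}
Let $\mu(m)=\min(m,2r-m)$. The left-hand side of the first identity is
the sum, over $k_1+\dots+k_4=2r$, of the monomials
$w_{k_1}w_{k_2}w_{k_3}w_{k_4}$ with the symmetric coefficients
$$
\sum_{j=2}^4\mu(k_1+k_j)-\sum_{j=1}^4\mu(k_j).
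$$
This coefficient vanishes if $k_1=0$. It also vanishes if $k_1\ge r$,
since both sums are then equal to $4r-2k_1$. So we may assume that
$w=\sum_{k=1}^{r-1}w_ky^k$.

Multiplication by $w$ now has the matrix $w_++zw_-$. Comparing the
coefficients of $z^0$ and $z^2$ in the matrix of $w^2$, we get
$$
w_+^2=\sum_{m<r}(w^2)_mS^m,\qquad w_-^2=\sum_{m<r}(w^2)_{2r-m}T^m .
$$
Since $\tr(S^mT^k)=(r-m)\,\delta_{mk}$ for $m<r$, it follows that
$$
\tr(w_+^2w_-^2)=\sum_{m<r}(r-m)(w^2)_m(w^2)_{2r-m}.
$$
The coefficient of $z^2$ in the trace of multiplication by $w^4$ is
$$
r(w^4)_{2r}=4\tr(w_+^2w_-^2)+2\tr(w_+w_-w_+w_-).
$$
Hence
$$
Q(w)=2\tr(w_+w_-w_+w_-)-2\tr(w_+^2w_-^2)=r(w^4)_{2r}-6\tr(w_+^2w_-^2).
$$
On the other hand, $\mu(m)=r-|r-m|$, so that
$$
\beta(w^2,w^2)=r(w^4)_{2r}-2\tr(w_+^2w_-^2),\qquad
\beta(w,w^3)=\Bigl(y\frac{dw}{dy}\,w^3\Bigr)_{2r}=\frac r2(w^4)_{2r}.
$$
This proves the first identity. For the second, the Leibniz rule gives
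$$
\cL\,\beta(s,s)=2\beta(s,\cL s)+6\beta(s_{a^2},s_{a^2})
-8\beta(s_a,s_{a^3}).
$$
Here $\cL s=0$ by Lemma~\ref{Lem:mult}, and $s_{a^k}=(s')^k$.
\end{proof}

\section{The $G$-function}\label{Sec:G}

\subsection{The formula}

Take formal solutions $e^{\varphi_i}v_i$ and a basis $P$ as in
Section~\ref{Sec:formal}. Let $v_i^\vee$ be the basis dual to $v_i$ with
respect to the $\cO((y))$-bilinear extension of $\eta$. Since $dM$ is
self-adjoint, the $e^{-\varphi_i}v_i^\vee$ are formal solutions of
$d+dM/z$.

By~\eqref{Eq:I}, the series $\eta(v_i,e)$ and $\eta(v_i^\vee,e)$ are
nonzero. After shrinking, they are powers of $y$ times units $f_i$ and
$f_i^\vee$ of $\cO[[y]]$. Put
$$
\ell_i=\varphi_i+\log f_i,\qquad
\ell_i^\vee=-\varphi_i+\log f_i^\vee,\qquad
s_i=\frac z2\,(\ell_i-\ell_i^\vee)\bmod y^{2r},
$$
and let $\ell_{i,0}\in\cO$ be the coefficient of $y^0$ in $\ell_i$. Note
that $s_i\equiv z\varphi_i$ modulo $y^r$.

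The series $z\ell_i$ is multiplicative only modulo $z$. The metric allows
us to gain one more order.

\begin{lemma}\label{Lem:s}
The map $s_i:U\to\C[y]/(y^{2r})$ is multiplicative.
\end{lemma}

\begin{proof}
Omit the index $i$ and write $\ell=\lambda+\nu$,
$\ell^\vee=-\lambda+\nu$, where $\nu\in\cO[[y]]$. Equation~\eqref{Eq:I}
and its version for $-z$ read
$$
\ell_{p\circ q}=z(\ell_p\ell_q+\ell_{p,q}),\qquad
\ell^\vee_{p\circ q}=-z(\ell^\vee_p\ell^\vee_q+\ell^\vee_{p,q}).
$$
Their half-difference, multiplied by $z$, is
$$
z\lambda_{p\circ q}=(z\lambda_p)(z\lambda_q)+z^2(\nu_p\nu_q+\nu_{p,q}).
$$
The last term vanishes modulo $z^2=y^{2r}$.
\end{proof}

Next, let $W=V\oplus yV\oplus\dots\oplus y^{r-1}V$, so that
$V\otimes\cO[[y]]=W\otimes\cO[[z]]$. Let $X:U\to\End W$ be the direct sum
of $r$ copies of $M$. Regard $P^{-1}$ as an $rN\times rN$ matrix over
$\cO[[z]]$, and expand it as
$$
P^{-1}=R_0(1+z\rho+\cdots).
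$$

\begin{theorem}\label{Thm:formula}
The form $\tr(\rho\,dX)$ has a primitive $\tau$, and the function
\begin{equation}\label{Eq:G}
G=-\frac{\tau}{2r}-\frac1{24}\sum_{i=1}^N\ell_{i,0}
+\frac1{8r}\sum_{i=1}^N\beta(s_i,s_i)
\end{equation}
solves Getzler's equation. Its derivative along $e$ is constant.
\end{theorem}

\begin{proof}
The gauge transformation $P^{-1}$ takes $d-dX/z$ to $d-A$, with $A$ as
in~\eqref{Eq:A}. As an $rN\times rN$ matrix, $A$ is block upper
triangular. Its $i$th diagonal block is multiplication by $d\varphi_i$.
By~\eqref{Eq:exponent}, the value of this block on $a$ is
$$
z^{-1}(u_i'+w_+)+w_-,\qquad\text{where } w=s_i' .
$$
In particular, the diagonal blocks of $A_1$ vanish, so
Lemma~\ref{Lem:tau} applies.

The $i$th diagonal block of $D$ is $u_i''+w_+'-[w_-,w_+]$. The matrix
$w_+'$ is nilpotent and commutes with $w_+$. So the trace of the square of
this block is $r(u_i'')^2+Q(s_i')$, and we obtain
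\begin{equation}\label{Eq:L1}
\cL\Bigl(-\frac\tau{2r}\Bigr)=\frac14\tr\bigl((M'')^2\bigr)
-\frac14\sum_i(u_i'')^2-\frac1{4r}\sum_iQ(s_i').
\end{equation}

The series $\ell_i$ starts with $u_i/z$. Taking the coefficient of $y^0$
in Lemma~\ref{Lem:log}, we get $\cL\ell_{i,0}=\cN u_i-6(u_i'')^2$. Since
$\sum du_i=\tr dM$, this gives
\begin{equation}\label{Eq:L2}
\cL\Bigl(-\frac1{24}\sum_i\ell_{i,0}\Bigr)
=-\frac1{24}\,\cN(\tr M)+\frac14\sum_i(u_i'')^2 .
\end{equation}
Finally, Lemmas~\ref{Lem:beta} and~\ref{Lem:s} give
\begin{equation}\label{Eq:L3}
\cL\Bigl(\frac1{8r}\sum_i\beta(s_i,s_i)\Bigr)=\frac1{4r}\sum_iQ(s_i').
\end{equation}
The sum of \eqref{Eq:L1}, \eqref{Eq:L2}, and \eqref{Eq:L3}
is~\eqref{Eq:Getzler}.

By~\eqref{Eq:I}, we have $\d_e\ell_i=1/z$ and $\d_e\ell_i^\vee=-1/z$.
Thus $\d_e\ell_{i,0}=0$ and $\d_es_i=1$. The form $\beta$ ignores constant
terms, so $\d_e\beta(s_i,s_i)=0$. Equation~\eqref{Eq:hess} with $q=e$
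shows that $\d_e\tau$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:genus1}]
It remains to pass from $G$ to cohomology classes. We use the following
theorem, announced by Getzler~\cite{Get} and proved by
Petersen~\cite{Pet}. The even homology of $\oM_{1,n}$ is spanned by the
strata. All relations among them are obtained by inserting, at one vertex
of a dual graph, a pull-back of the WDVV relation or of Getzler's
relation.

To a dual graph assign the contraction, by $\eta^{-1}$ along the edges, of
the derivatives of $F$ at its genus~$0$ vertices and of $G$ at its
genus~$1$ vertex. All derivatives are taken at the chosen point. The
derivatives of the WDVV equation and of~\eqref{Eq:Getzler} say that this
assignment respects the relations. It therefore defines classes
$\Omega_{1,n}$, which we take to vanish on odd homology.

The gluing axioms hold because gluing maps take products of strata to
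strata. The unit axiom holds on each stratum: a leg carrying $e$ at a
trivalent genus~$0$ vertex can be erased, and at any other vertex it gives
zero, because $\d_eF$ is quadratic and $\d_eG$ is constant.
\end{proof}

\subsection{Examples and uniqueness}

\begin{example}
At a semisimple point we can take $r=1$ and $P=\Psi(1+zR_1+\cdots)$, where
$Pe^{\diag(u_i)/z}$ is Givental's fundamental solution. The columns of
$\Psi$ are the normalized idempotents, and $\Delta_i^{-1}$ is the squared
length of the $i$th idempotent. Then $d\tau=-\sum R_1^{ii}du_i$,
$\ell_{i,0}=-\frac12\log\Delta_i$, and the last term of~\eqref{Eq:G} is
constant. We recover the formula of~\cite{DubZha,Giv1}:
$$
dG=\frac12\sum_iR_1^{ii}\,du_i+\frac1{48}\sum_id\log\Delta_i .
$$
\end{example}

\begin{example}\label{Ex:dim8}
Take coordinates $t,t^*,x,x^*$, a row $\bp\in\C^2$, and a column
$\bq\in\C^2$. Put
$$
F=\tfrac12t^2t^*+t\,(xx^*+\bp\bq)+\bp\,H(x)\,\bq,\qquad
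H_x=\begin{pmatrix}-x&1\\-x^2&x\end{pmatrix}.
$$
The unit is $\d/\d t$, and the WDVV equation reduces to the identity
$H_x^2=0$. The multiplication operators are block triangular. The block of
the pencil on the coordinates $\bq$ has exponents $t/z\pm ix/\sqrt z$, so
this manifold is not of exponential type.

Since $\tr(H_{xx}^2)=2$, Getzler's equation reads $\cL G=(x')^4$. At
$\bp=\bq=0$, for $a=\d/\d x$, the vectors $a^2$, $a^3$, $b$, and $c$ all
vanish. So there is no holomorphic solution near such a point. On the
other hand, let $f=q_2-xq_1$. The map $t+\eps x+\eps^2\log f$ to
$\C[\eps]/(\eps^3)$ is multiplicative, because $(-x,1)H_x=0$ and
$(-x,1)H_{xx}\bq=f$. Lemma~\ref{Lem:mult} then shows that
$G=\frac16(\log f)^2$ is a solution wherever $f\ne0$.
\end{example}

At a semisimple point the canonical coordinates form a multiplicative map
to $\C^N$. By Lemma~\ref{Lem:mult}, the kernel of $\cL$ consists of the
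affine functions of these coordinates. In all other cases it is much
larger.

\begin{proposition}
Near a generic point of a nowhere semisimple Frobenius manifold there is a
nonconstant function $w$ such that $G+h(w)$ solves Getzler's equation for
every holomorphic function $h$.
\end{proposition}

\begin{proof}
It suffices to find a multiplicative map $u+\eps w$ to
$\C[\eps]/(\eps^2)$ with $w$ nonconstant. Indeed, then $\cL w=0$, and
$\cL\,h(w)$ is a multiple of
$$
3(w_{a^2})^2-4w_aw_{a^3}=3(2u'w')^2-4w'\cdot3(u')^2w'=0 .
$$

If some $u_{i,k}$ is nonconstant, take the least such $k$ for this $i$. By
Lemma~\ref{Lem:s}, the map $u_i+\eps u_{i,k}$ is multiplicative.

Otherwise $\varphi_i=u_i/z$ for all $i$. The algebra is nowhere
semisimple, so two of the forms $du_i$ coincide, say $du_1=du_2$. The
ratio $f=\eta(v_2,e)/\eta(v_1,e)$ depends on $t$, by~\eqref{Eq:I} and the
independence of $v_1$ and $v_2$. With $\ell=\ell_1$, it satisfies
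$f_{p\circ q}=z(f_{p,q}+\ell_pf_q+\ell_qf_p)$. Take $u=u_1$, and let $w$
be the lowest nonconstant coefficient of $f$.
\end{proof}

\section{Group action orbits}\label{Sec:orbits}

We recall the Givental action in genus~$0$;
see~\cite{FabShaZvo,Giv3,ShaZvo}. Consider the formal germ of a pencil at
a point, which we take as the origin. Let $G_+$ be the group of series
$R(z)\in\End V[[z]]$ with $R(0)=1$. By Birkhoff factorization, every
$R\in G_+$ extends to a unique gauge transformation
$\widehat R\in\End V[[t,z]]$, $\widehat R(0,z)=R(z)$, that takes $d-dM/z$
to a connection of the same form $d-d\widetilde M/z$. We normalize
$\widetilde M(0)=0$ and write $\widetilde M=R.M$.

For a Frobenius manifold, the \emph{Givental group} is the subgroup
defined by $R^*(-z)R(z)=1$. For such an $R$, the solution $R.M$ comes from
a formal Frobenius manifold with the same $\eta$ and $e$, and with flat
coordinates $\widetilde t=\widetilde M(t)e$. This action lifts to an action
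on CohFTs in all genera~\cite{PPZ,Tel}. Conventions in the literature
differ by $R(z)\mapsto R(\pm z)^{\pm1}$, which does not affect the orbits.

\begin{lemma}\label{Lem:rigid}
Let $\Lambda\subset V[[t,z]]$ be a direct summand preserved by $z\nabla$.
Suppose that its fiber at $t=0$ is $V_1[[z]]$ for a subspace
$V_1\subset V$. Then $\Lambda=V_1[[t,z]]$, and $dM$ preserves $V_1$.
\end{lemma}

\begin{proof}
Choose a complement $V_2$ to $V_1$, and let $C_{ij}$ be the blocks of
$dM$. The module $\Lambda$ is the graph of a map $Y(t,z):V_1\to V_2$ with
$Y(0,z)=0$. Its invariance means that
$$
z\,dY=C_{21}+C_{22}Y-YC_{11}-YC_{12}Y .
$$
Suppose that $Y=O(t^k)$, $k\ge1$. In degree $k-1$ in $t$, the equation
says that $z\,dY$ equals $C_{21}$. One side is divisible by $z$ and the
other does not depend on $z$, so both vanish. By induction, $Y=0$ and
$C_{21}=0$.
\end{proof}

The next theorem shows what remains of~\cite[Theorem~4.1]{ShaZvo} when no
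assumption is made on the eigenvalues.

\begin{theorem}
A solution of the commutativity equation is of exponential type if and
only if, at a generic point, its $G_+$-orbit contains a solution that is
upper triangular in a constant basis.
\end{theorem}

\begin{proof}
For exponential type, Lemma~\ref{Lem:frame} applies with $r=1$. It gives a
complete flag of invariant direct summands. The element
$R=P(0,0)P(0,z)^{-1}$ makes this flag independent of $z$ at $t=0$. By
Lemma~\ref{Lem:rigid}, the solution $R.M$ is triangular.

Conversely, let $R.M$ be triangular, with diagonal entries
$\widetilde u_j$. Apply $\widehat R$ to a formal solution
$e^{\varphi_i}v_i$. The last nonzero component $f$ of $\widehat Rv_i$
satisfies $df=(d\widetilde u_j/z-d\varphi_i)f$ for some $j$. Comparing
orders in $y$ gives $d\varphi_i=d\widetilde u_j/z$.
\end{proof}

For Frobenius manifolds the flag must be compatible with the metric.

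\begin{definition}
A formal Frobenius manifold on $V$ is \emph{triangular} if there is a
constant complete flag $0=V_0\subset V_1\subset\dots\subset V_N=V$ such
that $V_j^\perp=V_{N-j}$, every $V_j$ is an ideal for all $t$, and
multiplication by $p$ acts on all the quotients $V_j/V_{j-1}$ by one and
the same scalar $\chi(p)$.
\end{definition}

The linear form $\chi$ has kernel $V_{N-1}$, and $\chi(e)=1$. Hence it
does not depend on~$t$.

\begin{theorem}\label{Thm:triangular}
At a generic point of a Frobenius manifold of exponential type, the orbit
of the Givental group contains a direct sum of triangular Frobenius
manifolds.
\end{theorem}

The splitting by eigenvalues in the proof is the usual spectral
decomposition of a pencil; see~\cite{HYZZ} for a general version. What we
add is the flag inside each block.

\begin{proof}
Group the solutions $e^{u_i/z}v_i$ according to the form $du_i$, and let
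$du_\alpha$ be the distinct forms. Shrink $U$ so that they are distinct at
every point. Let $H_\alpha$ be the $\C((z))$-span of the vectors $v_i$ in
the group $\alpha$, and let $N_\alpha$ be its dimension.

Put $\langle v,w\rangle=\eta(v(z),w(-z))$. For $v\in H_\alpha$ and
$w\in H_\gamma$ we have
$$
z\,d\langle v,w\rangle=(du_\gamma-du_\alpha)\langle v,w\rangle .
$$
So the spaces $H_\alpha$ are mutually orthogonal, and on each of them the
pairing is independent of $t$. It is a nondegenerate Hermitian form for
the involution $z\mapsto-z$ of $\C((z))$. Every element of $\C((z^2))$ is
of the form $f(z)f(-z)$, so all such forms of a given rank are equivalent.
We can therefore choose a basis of $H_\alpha$ whose Gram matrix is
antidiagonal.

For each $\alpha$, apply Lemma~\ref{Lem:frame} with this basis placed
first. We get invariant direct summands
$\Lambda_{\alpha,1}\subset\dots\subset\Lambda_{\alpha,N_\alpha}
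=\Lambda_\alpha$ of $V\otimes\cO[[z]]$. They satisfy
$$
\Lambda_{\alpha,j}\perp\Lambda_{\alpha,N_\alpha-j},\qquad
\Lambda_\alpha\perp\Lambda_\gamma\quad(\alpha\ne\gamma).
$$
On $\Lambda_\alpha/z\Lambda_\alpha$ the only eigenvalue of $dM$ is
$du_\alpha$. These reductions thus lie in different generalized
eigenspaces, and $V\otimes\cO[[z]]=\bigoplus\Lambda_\alpha$.

Now fix a point of $U$ and take it as the origin. Let
$V_{\alpha,j}\subset V_\alpha$ be the fibers of
$\Lambda_{\alpha,j}\subset\Lambda_\alpha$ at $t=0$, $z=0$. By counting
dimensions,
$$
V_{\alpha,j}^\perp=V_{\alpha,N_\alpha-j}\oplus
\bigoplus_{\gamma\ne\alpha}V_\gamma .
$$
A basis adapted to all the flags gives an element $B\in G_+$ that takes
every $V_{\alpha,j}[[z]]$ to $\Lambda_{\alpha,j}|_{t=0}$. Let
$h(z)=B^*(-z)B(z)$, so that $h^*(-z)=h(z)$. For $p\in V_{\alpha,j}$ and
$q\in V_{\alpha,j}^\perp$ we have $\eta(hp,q)=\langle Bp,Bq\rangle=0$.
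Hence $h$ preserves every $V_{\alpha,j}[[z]]$, and so does its square root
in $G_+$. The element
$$
R=h^{1/2}B^{-1}
$$
satisfies $R^*(-z)R(z)=1$ and takes $\Lambda_{\alpha,j}|_{t=0}$ to
$V_{\alpha,j}[[z]]$.

By Lemma~\ref{Lem:rigid}, $\widehat R$ takes $\Lambda_{\alpha,j}$ to
$V_{\alpha,j}[[t,z]]$. So every $V_{\alpha,j}$ is an ideal of the new
product for all $\widetilde t$, and all diagonal entries of
$d\widetilde M$ on $V_\alpha$ equal $du_\alpha$. Finally,
$V_\alpha\circ V_\gamma\subset V_\alpha\cap V_\gamma=0$ for
$\alpha\ne\gamma$. The mixed third derivatives of the new potential
therefore vanish, and it is a direct sum.
\end{proof}

\section{Higher genera}

Following Pandharipande and Zvonkine~\cite{PanZvo}, call a class in
$H^{\rm even}(\oM_g,\C)$ \emph{minimal} if its pull-backs under all gluing
maps vanish. The idea of deforming a CohFT by such classes is theirs. Let
$K_g$ be the space of minimal classes, and let $\pi:\oM_{g,n}\to\oM_g$ be
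the forgetful map.

\begin{proposition}\label{Prop:extension}
Let $\Omega_{0,n}$ be the genus~$0$ classes of a triangular Frobenius
manifold of dimension $N\ge2$. For any classes $\gamma_g\in K_g$, $g\ge2$,
the formulas
$$
\Omega_{1,n}=N\chi^{\otimes n},\qquad
\Omega_{g,n}=\chi^{\otimes n}\,\pi^*\gamma_g\quad(g\ge2)
$$
extend them to a CohFT.
\end{proposition}

\begin{proof}
Use $\eta$ to regard $\Omega_{0,n+2}(p_1,\dots,p_n,\cdot,\cdot)$ as an
endomorphism of $V$ with coefficients in $H^*(\oM_{0,n+2})$. We claim that
it preserves the flag and acts on each quotient $V_j/V_{j-1}$ by the
degree~$0$ class $\chi(p_1)\cdots\chi(p_n)$.

The strata span the homology of $\oM_{0,n+2}$~\cite{Kee}, so it suffices
to evaluate on a stratum. The result is a composition, along a tree, of
the symmetric operations
$$
m_k(q_1,\dots,q_k)=\d_{q_1}\cdots\d_{q_{k-1}}M(0)\,q_k,\qquad k\ge2 .
$$
In each argument these operations preserve the flag. Since $\chi$ is
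constant, the induced action on the quotients is zero for $k\ge3$, and it
is multiplication by $\chi$ of the other argument for $k=2$. On the top
quotient this says that $\chi\circ m_k=0$ for $k\ge3$ and
$\chi\circ m_2=\chi\otimes\chi$. Hence a trivalent tree acts on the
quotients by $\prod\chi(p_i)$, and any other tree acts by zero. The
trivalent trees are the strata of dimension~$0$, so the claim follows.

Let $\chi^\sharp\in V$ be the vector dual to $\chi$. It spans
$V_{N-1}^\perp=V_1$, which is contained in $V_{N-1}=\ker\chi$. We obtain
three identities:
\begin{align*}
\Omega_{0,n+1}(p_1,\dots,p_n,\chi^\sharp)&=\chi(p_1)\cdots\chi(p_n),\\
\Omega_{0,n+2}(p_1,\dots,p_n,\eta^{-1})&=N\chi(p_1)\cdots\chi(p_n),\\
\eta^{-1}(\chi,\chi)&=0 .
\end{align*}
The first is the gluing axiom in positive genus for a separating node with
a rational side. The second is the axiom for the nonseparating node in
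genus~$1$. For any other node in positive genus we have $g\ge2$, and both
branches lie on components of positive genus. The contraction with
$\eta^{-1}$ then vanishes by the third identity. The pull-back of
$\Omega_{g,n}$ vanishes as well, because $\gamma_g$ is minimal. The unit
axiom follows from $\chi(e)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:all}]
By Theorem~\ref{Thm:triangular}, an element $R$ of the Givental group takes
the germ to a direct sum of triangular blocks. A block of dimension~$1$
extends to the topological field theory
$\Omega_{g,n}(e,\dots,e)=\eta(e,e)^{1-g}$. The other blocks extend by
Proposition~\ref{Prop:extension}. Take the direct sum of these CohFTs and
apply $R^{-1}$. This proves existence.

If the manifold is nowhere semisimple, one of the blocks has dimension at
least~$2$. Vary the classes $\gamma_g$ in this block, keeping the other
blocks fixed. For the resulting direct sums, the tuples
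$(\Omega_{2,0},\dots,\Omega_{g,0})$ fill an affine space of dimension
$\sum_{h\le g}\dim K_h$.

By Poincar\'e duality, $K_h$ is dual to the quotient of
$H^{\rm even}(\oM_h)$ by the classes pushed forward from the boundary. This
quotient maps to $H^*(\cM_h)$, and its image contains the polynomials in
the $\kappa$-classes. By the theorem of Miller and Morita~\cite{Mil,Mor},
these classes satisfy no relation of a given degree when $h$ is large. Thus
$\dim K_h\to\infty$, and for large $g$ we have
$$
\sum_{h\le g}\dim K_h>N^2(3g-3).
$$

On the other hand, consider any one orbit of the Givental group. In the
graph formula for the action~\cite{PPZ}, the coefficient of $z^k$ of a
group element contributes only in complex degree at least $k$. So on this
orbit the tuple $(\Omega_{2,0},\dots,\Omega_{g,0})$ is a polynomial
function of the first $3g-3$ coefficients. It therefore lies in an
algebraic variety of dimension at most $N^2(3g-3)$. Countably many such
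varieties cannot cover our affine space.
\end{proof}

Finally, Theorem~\ref{Thm:genus1} has a consequence in all genera that
holds without any hypothesis. The \emph{tangent lift} of a Frobenius
manifold is its tensor product with the Frobenius algebra
$\C[\eps]/(\eps^2)$, with trace $x+\eps y\mapsto y$;
see~\cite{CMS,DLS}.

\begin{corollary}\label{Cor:tangent}
The tangent lift of any Frobenius manifold extends to a CohFT in all genera
at a generic point of its zero section.
\end{corollary}

\begin{proof}
The handle element of $\C[\eps]/(\eps^2)$ is $2\eps$, and its square is
zero. So the topological field theory $\omega$ of this algebra vanishes in
genus $g\ge2$. Let $\Omega$ be the CohFT in genus $\le1$ given by
Theorem~\ref{Thm:genus1}. Take $\Omega_{g,n}\otimes\omega_{g,n}$ for
$g\le1$, and zero for $g\ge2$. In genus $g\ge2$, every contraction in the
gluing axioms contains the factor $\omega_{g,n}=0$, so the axioms hold.
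\end{proof}

The pencil of the tangent lift has the same exponents as the original one.
Applying the corollary to Example~\ref{Ex:dim8}, we get a CohFT whose
Frobenius manifold is not of exponential type. So this hypothesis of
Theorem~\ref{Thm:all} is not necessary for an extension to exist.

\end{document}
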